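\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Cb{{\mathbb{C}}}\def\Db{{\mathbb{D}}}\def\Hb{{\mathbb{H}}}
\def\Nb{{\mathbb{N}}}\def\Rb{{\mathbb{R}}}\def\Zb{{\mathbb{Z}}}
\def\Ac{{\mathcal{A}}}\def\Bc{{\mathcal{B}}}\def\Fc{{\mathcal{F}}}
\def\Hc{{\mathcal{H}}}\def\Ic{{\mathcal{I}}}\def\Kc{{\mathcal{K}}}\def\Wc{{\mathcal{W}}}
\def\d{{\mathrm{d}}}\def\i{{\mathrm{i}}}\def\cL{{c_{\mathrm{L}}}}
\def\m{{\mathsf{m}}}\def\e{{\mathsf{e}}}\def\E{{\mathsf{E}}}
\def\V{{\mathsf{V}}}\def\B{{\mathsf{B}}}\def\vf{{\mathsf{v}}}
\def\etabf{{\boldsymbol{\eta}}}\def\epsbf{{\boldsymbol{\epsilon}}}
\def\lbf{{\mathbf{l}}}\def\nbf{{\mathbf{n}}}
\def\la{\langle}\def\ra{\rangle}\def\pa{\partial}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
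\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}

\title{Structure Constants and Conformal Bootstrap for\\ Boundary Compactified Imaginary Liouville Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Boundary Compactified Imaginary Liouville Theory (BCILT), the non-unitary Conformal Field Theory (CFT) constructed probabilistically by Xiao and Xie. First we compute its structure constants with both the bulk and the boundary potential present. The boundary three-point constant is a Selberg integral times an Askey--Wilson polynomial in the cosmological constants, and the bulk-boundary constant is a Morris integral times a Rogers--Macdonald polynomial. We then prove the conformal bootstrap on surfaces with boundary of every topology: each correlation function is an absolutely convergent sum of products of these two constants and Virasoro conformal blocks, where the singular terms are replaced by their finite parts. The proofs rest on two analytic continuations in Euclidean time. One turns the bulk potential into a sum over chord diagrams, and the other gives the spectral resolution of the non-self-adjoint strip semigroup.
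\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conformal bootstrap of Belavin--Polyakov--Zamolodchikov \cite{BPZ} predicts that a two-dimensional Conformal Field Theory (CFT) is determined by its spectrum and a few structure constants. Every correlation function should be a sum, over the spectrum, of products of these constants and of universal functions called conformal blocks. For a theory defined by a path integral, this is a statement to be proved, and for the real Liouville CFT it now has been. On closed surfaces, the structure constant was computed in \cite{KRV} and the bootstrap was established in \cite{GKRV}. On surfaces with boundary, the structure constants predicted in \cite{FZZ,Hos,PT} were derived in \cite{ARS,ARSZ}, and the bootstrap was established in \cite{GRW}.

Much less is known for path integrals with central charge below $1$, the range relevant to loop models. Guillarmou--Kupiainen--Rhodes \cite{GKR} constructed one on closed surfaces, the Compactified Imaginary Liouville Theory. Xiao--Xie \cite{XX1} extended it to the \textbf{Boundary Compactified Imaginary Liouville Theory} (\textbf{BCILT}). On a surface $(\Sigma,g)$ with Neumann boundary, the field $\phi$ takes values in $\Rb/2\pi R\Zb$ and has the action
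\[\frac{1}{4\pi}\int_{\Sigma}\big(|d\phi|_g^2+\i QK_g\phi+4\pi\mu e^{\i\beta\phi}\big)\,\d v_g+\frac{1}{2\pi}\int_{\pa\Sigma}\big(\i Qk_g\phi+2\pi\mu_\pa e^{\i\frac{\beta}{2}\phi}\big)\,\d\ell_g.\]
Here $\beta\in(0,\sqrt2)$, $Q=\frac\beta2-\frac2\beta$, $\mu\in\Cb$, and $\mu_\pa$ is complex and piecewise constant. The central charge is $\cL=1-6Q^2$, and the boundary operator $e^{\i\frac\eta2\phi}$ has weight $\Delta_\eta=\frac\eta2(\frac\eta2-Q)$.

Segal's axioms for BCILT are proved in \cite{XX1}, where two problems are left open. The first is to compute the structure constants. They are Coulomb gas integrals that mix real variables with complex ones, and \cite[Question 1]{XX1} asks whether such an integral has a closed form. The second is the bootstrap. Here the difficulty is that the Hamiltonian is not self-adjoint and that $\beta^2$ is rational, so that both the structure constants and the blocks can have poles on the spectrum. The sequel \cite{XX2} constructs Segal's semigroup and proves the Ward identities in preparation for both problems. It also announces work of Guillarmou, Rhodes and Xiao on the four-point function of the sphere away from these poles. In physics, boundary structure constants for the non-compact theory with $c\le1$ were recently proposed in \cite{BGPT}, without reference to a path integral.

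In this paper, we solve both problems.

\subsection{Sketch of the proof}

A bulk screening charge at $\theta+\i\tau$ in the upper half-plane comes with its mirror image $\theta-\i\tau$. We rotate all the variables $\tau$ simultaneously by a right angle in the complex plane. No singularity is crossed, and each conjugate pair becomes a chord $[\theta-\tau,\theta+\tau]$ on the boundary. The integrand acquires a phase that counts the crossings and nestings of the chords. Summing these phases with a transfer operator reduces the structure constants to classical integrals and $q$-series identities.

For the bootstrap, we cut the surface along arcs only, so that the bulk spectrum never appears. The amplitude $U(T)$ of a strip of length $T$ is triangular with respect to the electric charge, and we show that it is holomorphic for $\Re T>0$. A Cayley--Hamilton argument then gives a linear relation between $U(T),U(T+2\pi\i),U(T+4\pi\i),\ldots$. For generic charges, this relation splits $U$ into finitely many Laurent series in $e^{-T}$, which is a convergent spectral resolution. The Ward identities evaluate the other pieces of the surface on the eigenvectors. The physical charges need not be generic, and we reach them by Cauchy's formula.

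\subsection{Statement of the main results}

\begin{notation}
We write
\[\gamma=\frac{\beta^2}{4},\qquad q=e^{2\pi\i\gamma},\qquad\lambda=-\frac{\mu}{4\sin\pi\gamma},\qquad(x)_n=\prod_{k=0}^{n-1}(1-xq^k),\]
and $\binom nk_q$ is the Gaussian binomial coefficient. To a boundary charge $\eta_j$ we attach $a_j=\beta\eta_j/2$ and $\xi_j=e^{\i\pi a_j}$, and likewise without the index. The bound $\eta_j>Q$ of \cite{XX1} reads $a_j>\gamma-1$.
\end{notation}

A \textit{configuration} of size $N$ consists of $p$ bulk points $w_j$ and $r$ boundary points $y_k$ with $2p+r=N$. On the half-plane $\Hb$, we list it as $t=(t_1,\ldots,t_N)=(w_1,\bar w_1,\ldots,w_p,\bar w_p,y_1,\ldots,y_r)$. Configurations carry the complex measure
\[\d\nu_N=\sum_{2p+r=N}\frac{1}{p!\,r!}\prod_{j=1}^p(-\mu\,\d^2w_j)\prod_{k=1}^r(-\mu_\pa(y_k)\,\d y_k),\]
where $\d^2w$ is area and $\d y$ is length. Up to factors that do not involve $\mu$ or $\mu_\pa$, the two basic correlation functions of the disk are the following.
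\begin{itemize}
\item Let $\eta_1+\eta_2+\eta_3+N\beta=2Q$ with $N\in\Nb=\{0,1,\ldots\}$. Let $\mu_\pa$ equal $\mu_1,\mu_2,\mu_3$ on $(-\infty,0)$, $(0,1)$, $(1,\infty)$. The \textit{boundary three-point constant} is the integral over configurations in $\Hb$
\begin{equation}\label{defH}
H=\int\prod_{i<j}|t_i-t_j|^{2\gamma}\prod_i|t_i|^{a_1}|t_i-1|^{a_2}\,\d\nu_N.
\end{equation}
\item Let $2\alpha+\eta+N\beta=2Q$ with $N\in\Nb$. Let $\mu_\pa$ be constant, and put $\sigma=\beta Rm/2\in\Zb$, where $m$ is the magnetic charge of the bulk point. The \textit{bulk-boundary constant} is the integral over configurations in the unit disk $\Db$
\begin{equation}\label{defG}
\begin{split}
G=\int&\prod_j\Big(\frac{w_j}{\bar w_j}\Big)^\sigma|w_j|^{\alpha\beta}|1-w_j|^{2a}(1-|w_j|^2)^{2\gamma}\prod_{j<j'}|w_j-w_{j'}|^{4\gamma}|1-w_j\bar w_{j'}|^{4\gamma}\\
&\prod_ky_k^\sigma|1-y_k|^{a}\prod_{k<k'}|y_k-y_{k'}|^{2\gamma}\prod_{j,k}|w_j-y_k|^{4\gamma}\,\d\nu_N.
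\end{split}
\end{equation}
\end{itemize}

\begin{thm}[\textbf{Structure constants}]\label{thm-sc}
Suppose that all electric charges are greater than $Q$.

\emph{(1)} Let $A+B=\mu_2$ and $AB=\lambda$. Then
\[H=\frac{(-1)^N}{N!}\,\mathsf P_N\prod_{k=0}^{N-1}\frac{\Gamma(1+a_1+k\gamma)\,\Gamma(1+a_2+k\gamma)\,\Gamma(1+(k+1)\gamma)}{\Gamma(-a_3-k\gamma)\,\Gamma(1+\gamma)},\]
where
\[\mathsf P_N=\sum_{m+n=N}\binom Nm_q\frac{(\xi_1^2q^m)_n(\xi_2^2q^n)_m}{(\xi_1^2\xi_2^2q^{N-1})_N}\prod_{k=0}^{m-1}\big(A-\xi_1q^k\mu_1+\xi_1^2q^{2k}B\big)\prod_{k=0}^{n-1}\big(B-\xi_2q^k\mu_3+\xi_2^2q^{2k}A\big).\]
\emph{(2)} Let $A+B=\mu_\pa$ and $AB=\lambda$. Then
\[G=\frac{\big((-1)^{\sigma+1}2\pi\big)^N}{N!}\,\mathsf R_N\prod_{k=0}^{N-1}\frac{\Gamma(1+a+k\gamma)\,\Gamma(1+(k+1)\gamma)}{\Gamma(1+\frac a2+\sigma+k\gamma)\,\Gamma(1+\frac a2-\sigma+k\gamma)\,\Gamma(1+\gamma)},\]
where
\[\mathsf R_N=\sum_{k=0}^N\binom Nk_q\frac{(\xi)_k(\xi)_{N-k}}{(\xi)_N}A^kB^{N-k}.\]
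\end{thm}

The polynomial $\mathsf R_N$ is the Macdonald polynomial $P_{(N)}(A,B;q,\xi)$, that is, a monic Rogers polynomial in $\mu_\pa$. Its coefficients as a polynomial in $\mu$ and $\mu_\pa$ evaluate each of the integrals in \cite[Question 1]{XX1}. Write $\mu_j=A_j+B_j$ with $A_jB_j=\lambda$. By the generating function of Ismail--Wilson \cite{IW}, $\lambda^{-N/2}\mathsf P_N$ is the monic Askey--Wilson polynomial in $2\cos\theta=\mu_2/\sqrt\lambda$ with parameters $(\xi_1A_1,\xi_1B_1,\xi_2A_3,\xi_2B_3)/\sqrt\lambda$. From now on, these formulas define $H$ and $G$ as meromorphic functions of the charges, for each $N$.

To state the bootstrap, we describe surfaces in the following way.

\begin{defn}\label{def-plumb}
A \textit{plumbed surface} consists of the following data:
\begin{enumerate}
\item A finite set of \textit{pieces} $v$. Each is a copy of $\overline\Hb\cup\{\infty\}$ with either three special points on $\Rb$, or one special point $z\in\Hb$ and one on $\Rb$. Some of the real special points are \textit{nodes}. The other special points are the \textit{marked points}.
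\item For each node $j$, an injective holomorphic map $f_j$ from a neighborhood of $\overline\Db$ to $\Cb$ that sends $0$ to the node, commutes with conjugation, and has $f_j'(0)>0$. On each piece, the sets $f_j(\overline\Db)$ are disjoint and contain no marked point.
\item A partition of the nodes into pairs $e=\{j,j'\}$, called \textit{edges}, and lengths $T_e>0$. The set $E$ of edges is nonempty, and the resulting graph is connected.
\end{enumerate}
The surface $\Sigma$ is obtained by removing the sets $f_j(\Db)$ and attaching, for each edge, the strip $\{u\in\overline\Hb:e^{-T_e}\le|u|\le1\}$ by the maps $f_j(u)$ and $f_{j'}(-e^{-T_e}/u)$. We give $\Sigma$ a conformal metric $g$ that extends smoothly to the double, equals $|du|^2/|u|^2$ near the strips, and does not depend on the $T_e$ on the pieces.
\end{defn}

We assume that every edge that disconnects the graph has marked points on both sides. Every compact connected marked Riemann surface with nonempty boundary has such a presentation, possibly after adding boundary points of charge $0$. Indeed, take thin collars of a maximal system of disjoint geodesic arcs orthogonal to the boundary, and cap off the complementary regions with half-disks. Then add a marked point, in a new piece, in the middle of each strip that lies on a cycle of the graph. Other metrics are covered by the Weyl anomaly.

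As in \cite{XX1}, let $\beta R\in2\Zb$ and $QR\in4\Zb$. Bulk marked points carry charges $\alpha\in\frac1R\Zb$ and $m\in\Zb$, and boundary marked points carry charges $\eta\in\frac2R\Zb$, with $\alpha,\eta>Q$. The function $\mu_\pa$ jumps only at marked points. We denote the BCILT correlation function by $\la V\ra_{\Sigma,g}$.

In sums over the special points of a piece, a bulk point is always counted twice. A \textit{labeling} $\etabf$ extends the given charges by a charge $\eta_j\in\frac2R\Zb$ at each node, such that
\[\eta_j+\eta_{j'}=2Q\quad\text{on each edge},\qquad N_v:=\tfrac1\beta\big(2Q-\text{sum of the charges of }v\big)\in\Nb\quad\text{on each piece}.\]
Let $C_v(\etabf)$ be the constant $H$ or $G$ of the piece $v$, with $N=N_v$. Put $\Delta_e=\Delta_{\eta_j}=\Delta_{\eta_{j'}}$.

We recall the definition of the Virasoro conformal block of the double of $\Sigma$. Attach to each node the Verma module of weight $\Delta_{\eta_j}$. Let $\rho_v$ be the multilinear form on the modules of $v$ that satisfies the Ward identities in the coordinates $f_j$, with primary fields at the marked points. At $z$ and $\bar z$, these have weights $\Delta_{\alpha+Rm}$ and $\Delta_{\alpha-Rm}$. Such a form is determined by its value on the highest weight vectors, which we take to be
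\begin{equation}\label{normalization}
\prod_jf_j'(0)^{\Delta_{\eta_j}}\prod_{\text{cyclic}}|p_1-p_2|^{\Delta_3-\Delta_1-\Delta_2}.
\end{equation}
Here $p_1,p_2,p_3$ are the special points (including $\bar z$), and $\Delta_1,\Delta_2,\Delta_3$ are the weights of their electric charges. On each edge, pair the two modules so that the highest weight vectors pair to $1$ and $L_n$ has transpose $(-1)^nL_{-n}$. Let $\mathsf K_{e,l}$ be the inverse of this pairing at level $l$. The conformal block is the series $\sum_{\lbf\in\Nb^E}\Bc_\lbf$, where
\[\Bc_\lbf(\etabf)=\prod_ee^{-T_e(\Delta_e+l_e-\cL/24)}\;\Big(\bigotimes_v\rho_v\Big)\Big(\bigotimes_e\mathsf K_{e,l_e}\Big).\]

Finally, choose real numbers $\epsbf$, one for each special point, that are nonzero at the nodes and sum to zero on each edge and on each piece. They exist because every edge lies on a cycle or on a path between two marked points. Replacing the electric charges $\etabf$ by $\etabf+\zeta\epsbf$ does not change the $N_v$.

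\begin{thm}[\textbf{Conformal bootstrap}]\label{thm-boot}
For all $T_e>0$ and all $\mu,\mu_\pa$, we have
\[\la V\ra_{\Sigma,g}=C\sum_{\text{labelings }\etabf}\;\sum_{\lbf\in\Nb^E}\;\operatorname*{f.p.}_{\zeta=0}\Big[\Bc_\lbf(\etabf+\zeta\epsbf)\prod_vC_v(\etabf+\zeta\epsbf)\Big],\]
and the double series converges absolutely. Here $\operatorname{f.p.}$ is the constant term of the Laurent expansion, and $C\neq0$ does not depend on $\mu$, $\mu_\pa$ or the $T_e$.
\end{thm}

When a term has no pole, its finite part is its value. Otherwise the finite part contains powers of the $T_e$, which are logarithms of the plumbing parameters $e^{-T_e}$. As a concrete example, the disk with four boundary points has one edge, and the sum is over the $N+1$ intermediate charges $\eta_1+\eta_2+k\beta$ with $0\le k\le N$. In higher topology, there is in addition one lattice sum for each independent cycle.

Let us indicate what is taken from earlier work. For $\mu=0$ and a single nonzero boundary constant, Theorem \ref{thm-sc} reduces to the Selberg and Morris integrals. For $N=2$, related integrals appear in \cite{BW}. The substitution $\mu_\pa=A+B$ is that of \cite{FZZ}. One expects $H$ and $G$ to be continuations in the coupling of residues of the formulas of \cite{PT,Hos}, and Lenells--Roussillon \cite{LR} showed that the Virasoro fusion kernel degenerates to Askey--Wilson polynomials. Our proof uses no result on the real theory. The contour relations in Section \ref{sec-sc} are those of Dotsenko--Fateev \cite{DF}, and the $q$-commutation of screening charges is familiar from \cite{FeW,GS}. The coding of matchings by labeled paths is classical \cite{Fl,KZ}, and related sums over periodic matchings occur in \cite{MW}. The plan of the bootstrap proof (gluing, spectral resolution, Ward identities) is that of \cite{GKRV,GRW}, where the spectral step relies on self-adjointness.

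\subsection{Open questions and future works}

Our method needs a nonempty boundary. It says nothing about closed surfaces or about cuts along circles, and we keep the restriction $\beta^2<2$ of \cite{XX1}. The finite parts in Theorem \ref{thm-boot} determine all logarithmic terms, but we do not identify the indecomposable Virasoro modules behind them. It would also be interesting to compare Theorem \ref{thm-sc} with the proposal of \cite{BGPT}.

\subsection{Organization of the paper}

Section \ref{sec-pre} collects preliminaries. Section \ref{sec-wick} reduces the bulk potential to chord diagrams, and Section \ref{sec-sc} proves Theorem \ref{thm-sc}. Section \ref{sec-free} writes the free amplitudes in Fock space and estimates them. Section \ref{sec-spec} gives the spectral resolution of the strip, and Section \ref{sec-boot} proves Theorem \ref{thm-boot}. The last three sections use Sections \ref{sec-wick} and \ref{sec-sc} only through the formulas for $H$ and $G$.

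\section{Preliminaries}\label{sec-pre}

\subsection{Coulomb gas integrals}\label{sec-cg}

From \cite{XX1} we use the Weyl anomaly and the gluing theorem \cite[Theorem 1.2]{XX1}, both only for the \textit{free} theory $\mu=\mu_\pa=0$. We also use the following expansion \cite[Sections 7.1 and 8]{XX1}. Define $N$ by $2\sum\alpha+\sum\eta+N\beta=2Q\chi(\Sigma)$, where the sums are over the marked points. The correlation function vanishes unless $N\in\Nb$, and in that case
\begin{equation}\label{expansion}
\la V\ra_{\Sigma,g}=\int\Big\la V\prod_je^{\i\beta\phi(w_j)}\prod_ke^{\i\frac\beta2\phi(y_k)}\Big\ra^{\rm free}_{\Sigma,g}\,\d\nu_N.
\end{equation}
Since $\Delta_\beta=1$, the integrand is a density in each variable, and the integral can be computed in any conformal coordinates.

A \textit{charge distribution} is a finite sum $\m=\sum\eta_i\delta_{u_i}$, with $\eta_i\in\Cb$ and distinct $u_i\in\Cb$, that is invariant under $u\mapsto\bar u$. We put
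\[\E(\m)=\prod_{i<j}|u_i-u_j|^{\eta_i\eta_j/2},\qquad\beta\delta_t=\beta\sum_i\delta_{t_i}.\]
On $\Hb$, a boundary insertion contributes $\eta\delta_x$ and a bulk insertion contributes $\alpha(\delta_z+\delta_{\bar z})$. By the Gaussian calculation of \cite[Section 8]{XX1}, the free correlation function vanishes unless the total charge is $2Q$. It then equals $\E(\m)$ times a constant and the Weyl factors of the insertions. For total charge $2Q$, $\E(\m)$ is M\"obius covariant with weights $\Delta_{\eta_i}$.

A magnetic charge at $z$ adds $Rm\vartheta$ to the field, where $\vartheta(p)=\arg\frac{p-z}{p-\bar z}+\mathrm{const}$. This multiplies the correlation function by a nonzero constant and by the \textit{magnetic factor} $\exp(\frac{\i\sigma}{\beta}\int\vartheta\,\d\m)$, where the integral omits $z$ and $\bar z$. Mapping the marked points to their standard positions gives \eqref{defH} and \eqref{defG}.

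The two neutrality conditions read $a_1+a_2+a_3=-2-2\gamma(N-1)$ and $\alpha\beta+a=-2-2\gamma(N-1)$. For fixed $N$ and $\sigma$, the integrals converge absolutely and are holomorphic on the convex domains
\begin{equation}\label{domains}
\{0<\Re\gamma<\tfrac12,\ \Re a_1,\Re a_2,\Re a_3>-1\},\qquad\{0<\Re\gamma<\tfrac12,\ \Re a>-1,\ \Re(\alpha\beta)>-2\}.
\end{equation}
For $H$, this follows from $|t_i-t_j|\le(1+|t_i|)(1+|t_j|)$. For $G$, the pair interactions are bounded. We prove Theorem \ref{thm-sc} on these domains. They contain the range of the theorem, and the denominators of $\mathsf P_N$ and $\mathsf R_N$ do not vanish on them.

The Selberg and Morris formulas \cite{FW} state that
\[S_N=\int_{[0,1]^N}\prod_{i<j}|t_i-t_j|^{2\gamma}\prod_it_i^{a_1}(1-t_i)^{a_2}\,\d t_i,\qquad M_N=\int_{(\pa\Db)^N}\prod_{i<j}|y_i-y_j|^{2\gamma}\prod_iy_i^\sigma|1-y_i|^a\,\d y_i\]
are equal, respectively, to the product of Gamma functions in Theorem \ref{thm-sc}(1) and to $((-1)^\sigma2\pi)^N$ times the product in Theorem \ref{thm-sc}(2). Thus we have to prove
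\begin{equation}\label{goal}
H=\frac{(-1)^N}{N!}S_N\mathsf P_N,\qquad G=\frac{(-1)^N}{N!}M_N\mathsf R_N.
\end{equation}
We may assume $N\ge1$.

\subsection{$q$-series}

Suppose that $q$ is not a root of unity. We define the formal power series $e_q(x)=\sum_nx^n/(q)_n$ and $(x)_\infty=1/e_q(x)$, so that $(x)_n=(x)_\infty e_q(xq^n)$. We use the following formal identities \cite[Chapter 1]{GR}:
\begin{gather}
e_q(X+Y)=e_q(X)e_q(Y)\quad\text{if }YX=qXY,\qquad\qquad\sum_n\frac{(b)_n}{(q)_n}x^n=\frac{(bx)_\infty}{(x)_\infty},\label{qbin}\\
\frac{(B'z)_\infty}{(A''z)_\infty(B''z)_\infty}=\sum_m\frac{(-A')^m(A''/A')_m(B''/A')_m}{q^{m(m-1)/2}\,(q)_m}\,z^m\,e_q(A'q^{-m}z)\quad\text{if }A'B'=A''B''\ne0.\label{qgauss}
\end{gather}
After multiplication by $(A'z)_\infty$, \eqref{qgauss} is the $q$-Gauss sum in base $q^{-1}$, with upper parameters $A'/A''$, $A'/B''$ and lower parameter $A'z/q$.

\section{Wick rotation of the bulk potential}\label{sec-wick}

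To a boundary constant $\mu_\pa=A+B$ with $AB=\lambda$, we attach an operator $J$ on power series in $s$:
\begin{equation}\label{defJ}
Jf(s)=\frac{f(s)-(1-As)(1-Bs)f(qs)}{s},\qquad Js^h=(1-q^h)s^{h-1}+\mu_\pa q^hs^h-\lambda q^hs^{h+1}.
\end{equation}
We write $J_j$ for the operator attached to $\mu_j$, and $K_\xi f(s)=f(\xi s)$. The coefficient of $s^h$ is denoted by $[s^h]$.

\subsection{The half-plane}

For $\nbf=(n_1,n_2,n_3)$ with $|\nbf|=N$, let $I(\nbf)$ be the Lebesgue integral of the integrand of \eqref{defH} over real $t_1<\cdots<t_N$, with $n_1,n_2,n_3$ points in $(-\infty,0)$, $(0,1)$, $(1,\infty)$.

\begin{prop}\label{wick1}
Suppose $0<\gamma<\frac12$, $a_1,a_2\in(-1,0)$ and $a_1+a_2+4\gamma(N-1)<-1$. Then
\[H=(-1)^N\sum_{|\nbf|=N}W(\nbf)I(\nbf),\qquad W(\nbf)=[s^0]\,J_1^{n_1}K_{\xi_1}J_2^{n_2}K_{\xi_2}J_3^{n_3}1.\]
\end{prop}

\begin{proof}
\textbf{Step 1: Rotation.} Fix $p$ and $r$, and write $w_j=\theta_j+\i\tau_j$. The factors of the integrand that involve bulk points are
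\[(2\tau_j)^{2\gamma},\qquad\big((\theta_j-\theta_{j'})^2+(\tau_j\pm\tau_{j'})^2\big)^{2\gamma},\qquad\big((\theta_j-y_k)^2+\tau_j^2\big)^{2\gamma},\qquad(\theta_j^2+\tau_j^2)^{a_1},\qquad((\theta_j-1)^2+\tau_j^2)^{a_2}.\]
Replace every $\tau_j$ by $\kappa\tau_j$, and $\d\tau_j$ by $\kappa\,\d\tau_j$. For $\Re\kappa>0$ and real $(X,Y)\neq0$, the number $X^2+\kappa^2Y^2$ avoids $(-\infty,0]$, and its modulus is comparable to $X^2+Y^2$ locally uniformly in $\kappa$. With principal branches, the integral is therefore holomorphic in $\kappa$. It is constant for $\kappa>0$ by a change of variables, hence constant.

Let $\kappa\to\i$ along the unit circle. There $|X^2-Y^2|\le|X^2+\kappa^2Y^2|\le X^2+Y^2$. Let $t_1,\ldots,t_N$ now denote the real numbers $\theta_j\pm\tau_j$ and $y_k$. The integrand is dominated by a multiple of $\prod_i|t_i|^{a_1}|t_i-1|^{a_2}(1+|t_i|)^{4\gamma(N-1)}$, which is integrable, so we may pass to the limit.

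The limit of $(X^2+\kappa^2Y^2)^b$ is $|X^2-Y^2|^b$, times $e^{\i\pi b}$ if $|X|<|Y|$. Hence we obtain the integrand of \eqref{defH} at the real points $t_i$, times a phase. Call $[\theta_j-\tau_j,\theta_j+\tau_j]$ a \textit{chord} and $y_k$ a \textit{singleton}. The phase has the following factors:
\begin{itemize}
\item $q$ for each pair of overlapping chords, and a second $q$ if one contains the other;
\item $q$ for each pair of a chord and a singleton inside it;
\item $\xi_1$ for each chord containing $0$, and $\xi_2$ for each chord containing $1$.
\end{itemize}
In addition, $(2\kappa\tau_j)^{2\gamma}$ and the measure give each chord the factor $-\mu\cdot\frac\i2e^{\i\pi\gamma}=-\lambda(1-q)$. The singletons give their constants $\mu_j$ and the sign $(-1)^r=(-1)^N$. Ordering the $t_i$ and summing over $p$, we get the formula for $H$, where $W(\nbf)$ is the total weight of all partial matchings of the $N$ ordered points.

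\textbf{Step 2: The transfer operator.} Read a matching from right to left, and let $h$ be the number of chords currently open. Assign the following weights:
\begin{itemize}
\item $\mu_jq^h$ to a singleton, and $\xi_j^h$ to a marked point;
\item $-\lambda q^h$ to the opening of a chord;
\item $(1-q)q^k$ to the closing of a chord, where the \textit{label} $k\in\{0,\ldots,h-1\}$ is the number of open chords older than it.
\end{itemize}
Two overlapping chords receive one $q$ when the younger opens, and another if the younger closes first. Thus the product of these weights is the weight of the matching. The sequence of heights $h$ and the labels determine the matching, and all labels can occur. Summing over the labels gives the matrix elements in \eqref{defJ}.
\end{proof}

\subsection{The punctured disk}

\begin{prop}\label{wick2}
Suppose $0<\gamma<\frac12$, $-1<\Re a<-2\gamma(N-1)$ and $\Im a>0$, so that $|\xi|<1$. Then
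\[G=\frac{(-1)^N}{N!}M_N\,(1-\xi q^N)\sum_{h\ge0}\xi^h\,[s^h]J^Ns^h.\]
\end{prop}

\begin{proof}
\textbf{Step 1: Rotation.} Write $w=e^{\i\theta-\tau}$ and $\mathsf c(X,Y)=2\cosh Y-2\cos X$. Then
\[|w-w'|^2=|ww'|\,\mathsf c(\theta-\theta',|\tau-\tau'|),\qquad|1-w\bar w'|^2=|ww'|\,\mathsf c(\theta-\theta',\tau+\tau'),\qquad1-|w|^2=2|w|\sinh\tau,\]
and $\d^2w=|w|^2\,\d\theta\,\d\tau$. The total power of each $|w_j|$ in \eqref{defG} is $\alpha\beta+a+2\gamma(N-1)+2=0$. We again replace $\tau_j$ by $\kappa\tau_j$, using for $Y\ge0$ the branches
\[\mathsf c(X,\kappa Y)^b=e^{b\kappa Y}(1-e^{-\kappa Y+\i X})^b(1-e^{-\kappa Y-\i X})^b,\qquad(2\sinh\kappa\tau)^{2\gamma}=e^{2\gamma\kappa\tau}(1-e^{-2\kappa\tau})^{2\gamma}.\]
Put $b_0=a+2\gamma(N-1)$. For bounded $\kappa$ with $\Re\kappa>0$, the integrand is at most a constant times
\[\prod_je^{\tau_j\Re(\kappa b_0)}\,|1-e^{-\kappa\tau_j+\i\theta_j}|^{\Re a}\,|1-e^{-\kappa\tau_j-\i\theta_j}|^{\Re a}.\]
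So the integral is holomorphic on the cone $\{\Re\kappa>0,\ \Re(\kappa b_0)<0\}$. This cone contains the positive axis, so the integral is constant on it.

Take $\kappa=\varepsilon+\i$ with $\varepsilon\downarrow0$. Then $\Re(\kappa b_0)\le-\Im a$, and $|1-\varrho e^{\i x}|\ge\frac12|1-e^{\i x}|$ for $0\le\varrho\le1$. Dominated convergence therefore applies. In the limit, the argument of $\mathsf c(X,\kappa Y)$ is $\pi\,\#\{k\in\Zb:|X+2\pi k|<Y\}$, and the argument of $\sinh\kappa\tau$ is $\frac\pi2+\pi\lfloor\tau/\pi\rfloor$.

Extend the chords and singletons $2\pi$-periodically to $\Rb$, with marked points at $2\pi\Zb$. The limiting phase is that of Proposition \ref{wick1}, counted once per period. In particular, $\lfloor\tau/\pi\rfloor$ counts the overlaps of a chord with its own translates. The rest of the integrand is that of $M_N$ at the points $y_k$ and $e^{\i(\theta_j\pm\tau_j)}$. Thus $G=\frac{(-1)^N}{N!}M_NW^\circ$, where $W^\circ$ is the total weight of all periodic partial matchings with $N$ points per period.

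\textbf{Step 2: The trace.} Reading one period of a matching gives a closed path of heights, with a label at each closing step. The total weight of all closed labeled paths is $\sum_h\xi^h[s^h]J^Ns^h$. It converges absolutely, since the number of such paths starting at height $h$ is polynomially bounded in $h$.

Conversely, repeat a closed labeled path periodically, and let $k$ be the minimum of all its heights and labels. If $k=0$, the oldest open chord closes at least once per period. Then every chord is finite, and the path comes from a unique periodic matching. If $k\ge1$, the $k$ oldest chords never close, and the path does not come from a matching. Subtracting $k$ from all heights and labels is a bijection onto the paths with minimum $0$, and it divides the weight by $(\xi q^N)^k$. Hence the total weight is $W^\circ/(1-\xi q^N)$.
\end{proof}

\section{Structure constants}\label{sec-sc}

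Both sides of \eqref{goal} are holomorphic on \eqref{domains} and continuous in $A,B$. We may therefore assume the hypotheses of Proposition \ref{wick1} or \ref{wick2}, that $\gamma$ is irrational, and that $\lambda\ne0$. By \eqref{defJ},
\begin{equation}\label{conj}
J=FDF^{-1},\qquad\text{where }F(s)=(As)_\infty(Bs)_\infty\text{ and }Ds^h=(1-q^h)s^{h-1}.
\end{equation}

\subsection{The bulk-boundary constant}

\begin{proof}[Proof of Theorem \ref{thm-sc}(2)]
Write $F=\sum F_is^i$ and $1/F=\sum\tilde F_js^j$. By \eqref{conj},
\[[s^h]J^Ns^h=\sum_{i+j=N,\ i\le h}F_i\tilde F_j\,(q^{h-i+1})_N.\]
By \eqref{qbin}, $\sum_{h\ge0}\xi^h(q^{h+1})_N=(q)_N/(\xi)_{N+1}$. Therefore
\[(1-\xi q^N)\sum_h\xi^h[s^h]J^Ns^h=\frac{(q)_N}{(\xi)_N}\,[s^N]\frac{F(\xi s)}{F(s)}=\mathsf R_N,\]
where the last step is \eqref{qbin} again. Proposition \ref{wick2} now gives \eqref{goal}.
\end{proof}

\subsection{The boundary three-point constant}

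Consider the algebra generated by $X_1,X_2,X_3$ with $X_jX_i=qX_iX_j$ for $i<j$. Write $X^\nbf=X_1^{n_1}X_2^{n_2}X_3^{n_3}$ and $(q)_\nbf=\prod_j(q)_{n_j}$. Define a linear form by $\Ic(X^\nbf)=(q)_\nbf I(\nbf)$ if $|\nbf|=N$, and $\Ic(X^\nbf)=0$ otherwise. Put
\[Y=\xi_1^{-1}X_1+X_2+\xi_2X_3,\qquad Y'=\xi_1X_1+X_2+\xi_2^{-1}X_3.\]

\begin{lem}\label{contour}
We have $\Ic(YX^\nbf)=\Ic(X^\nbf Y')=0$ for all $\nbf$. For $m+n=N$,
\[\Ic(X_1^mX_3^n)=(-\xi_1)^m(-\xi_2)^nq^{\binom m2+\binom n2}\,\frac{(\xi_1^2q^m)_n(\xi_2^2q^n)_m}{(\xi_1^2\xi_2^2q^{N-1})_N}\,\frac{(q)_NS_N}{N!}.\]
\end{lem}

\begin{proof}
Let $|\nbf|=N-1$, and fix $N-1$ real points $t_i$ distributed according to $\nbf$. The function $(-t)^{a_1}(1-t)^{a_2}\prod_i(t_i-t)^{2\gamma}$ is holomorphic in the lower half-plane and is $O(|t|^{-2-a_3})$ at infinity. So its integral over $\Rb$ vanishes. Its phase gains a factor $q$ at each $t_i$, $\xi_1$ at $0$, and $\xi_2$ at $1$. Let $\Ic_j$ be the value of $\Ic$ on $X^\nbf$ with $n_j$ increased by one. Integrating over the $t_i$ gives the first of the relations
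\[\xi_1^{-1}\Ic_1+q^{n_1}\Ic_2+\xi_2q^{n_1+n_2}\Ic_3=0,\qquad\xi_1q^{n_2+n_3}\Ic_1+q^{n_3}\Ic_2+\xi_2^{-1}\Ic_3=0.\]
The second comes from the upper half-plane in the same way. These are the two vanishing statements. Solving them,
\[\Ic_1=-\xi_1q^{n_1}\frac{1-\xi_2^2q^{N-1-n_1}}{1-\xi_1^2\xi_2^2q^{N-1+n_2}}\,\Ic_2,\qquad\Ic_3=-\xi_2q^{n_3}\frac{1-\xi_1^2q^{N-1-n_3}}{1-\xi_1^2\xi_2^2q^{N-1+n_2}}\,\Ic_2.\]
We iterate, starting from $\Ic(X_2^N)=(q)_NS_N/N!$.
\end{proof}

Let $A,B$ belong to $\mu_2$, and put
\[c_m=\frac{\prod_{k<m}(A-\xi_1q^k\mu_1+\xi_1^2q^{2k}B)}{(-\xi_1)^mq^{\binom m2}(q)_m},\qquad c_n'=\frac{\prod_{k<n}(B-\xi_2q^k\mu_3+\xi_2^2q^{2k}A)}{(-\xi_2)^nq^{\binom n2}(q)_n}.\]

\begin{lem}\label{factor}
With $W(\nbf)$ defined for all $\nbf\in\Nb^3$ by the formula in Proposition \ref{wick1}, we have
\[\sum_\nbf W(\nbf)\frac{X^\nbf}{(q)_\nbf}=\sum_{m,n}c_mc_n'\;e_q(Aq^{-m}Y)\,X_1^mX_3^n\,e_q(Bq^{-n}Y').\]
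\end{lem}

\begin{proof}
We compare symbols, obtained by replacing $X^\nbf$ by $z_1^{n_1}z_2^{n_2}z_3^{n_3}$ with commuting $z_j$. Put $u=\xi_1z_1$, $u'=\xi_2z_3$, and
\[\Xi=\sum_{i,j}q^{ij}\,\frac{(Au')^i(Bu)^j}{(q)_i(q)_j}\,e_q(Aq^jz_2)\,e_q(Bq^iz_2).\]
On the right-hand side, factor each $e_q$ into three by \eqref{qbin}. Reordering $X^{\mathbf i}X_1^mX_3^nX^{\mathbf j}$ produces $q$ to the power $m(i_2+i_3)+n(j_1+j_2)+j_1(i_2+i_3)+j_2i_3$. Hence the term $(m,n)$ has symbol
\[c_mz_1^m\,e_q(Aq^{-m}z_1/\xi_1)\cdot c_n'z_3^n\,e_q(Bq^{-n}z_3/\xi_2)\cdot\Xi.\]
Let $F^{(j)}$ be the series $F$ attached to $\mu_j$. We sum with \eqref{qgauss}, taking $(A',B')=(A/\xi_1,B\xi_1)$ and then $(B/\xi_2,A\xi_2)$. The symbol of the right-hand side is
\begin{equation}\label{symbol}
\frac{(Bu)_\infty}{F^{(1)}(z_1)}\,\frac{(Au')_\infty}{F^{(3)}(z_3)}\,\Xi.
\end{equation}

The symbol of the left-hand side is $\Wc=[s^0]\,e_q(z_1J_1)K_{\xi_1}e_q(z_2J_2)K_{\xi_2}e_q(z_3J_3)1$. By \eqref{defJ}, we have $J_2(Bs)_i=Bq^i(Bs)_i+A(Bs)_{i+1}$. The two terms of this operator $q$-commute, so \eqref{qbin} gives
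\begin{equation}\label{expJ}
e_q(zJ_2)(Bs)_i=e_q(Bq^iz)\sum_k\frac{(Az)^k}{(q)_k}(Bs)_{i+k}.
\end{equation}
The same formula for $J_3$ with $i=0$ gives $e_q(z_3J_3)1=(\lambda z_3s)_\infty/F^{(3)}(z_3)$. Applying $K_{\xi_2}$ turns the numerator into $(ABu's)_\infty=(Au')_\infty\sum_i\frac{(Au')^i}{(q)_i}(Bs)_i$. Finally, \eqref{conj} gives $[s^0]\,e_q(z_1J_1)K_{\xi_1}f=f(u)/F^{(1)}(z_1)$. Thus
\[\Wc=\frac{(Au')_\infty}{F^{(1)}(z_1)F^{(3)}(z_3)}\sum_{i,k}\frac{(Au')^i(Az_2)^k}{(q)_i(q)_k}\,e_q(Bq^iz_2)\,(Bu)_{i+k}.\]
Substituting $(Bu)_{i+k}=(Bu)_\infty\sum_j\frac{(Bu)^j}{(q)_j}q^{j(i+k)}$ and summing over $k$ gives \eqref{symbol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sc}(1)]
Apply $\Ic$ to Lemma \ref{factor}. By Proposition \ref{wick1}, the left-hand side gives $(-1)^NH$. By Lemma \ref{contour}, the right-hand side gives $\sum_{m+n=N}c_mc_n'\,\Ic(X_1^mX_3^n)=S_N\mathsf P_N/N!$.
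\end{proof}

\subsection{One-point and two-point constants}

Question 2 of \cite{XX1} asks what plays the role of the bulk one-point and boundary two-point constants, since neutrality puts them outside the range $\alpha,\eta>Q$. Natural candidates are now available by meromorphic continuation.

\begin{cor}
Let $N\ge1$, and suppose $q^k\ne1$ for $0<k<N$. For $\sigma=0$, $\eta=0$ and $\alpha=Q-N\beta/2$,
\[G=\frac{(-2\pi)^N\,\Gamma(1+N\gamma)}{N!\,\Gamma(1+\gamma)^N}\,(A^N+B^N).\]
For generic $a_2$, the residue of $H$ in the variable $a_1$ at $\eta_1=Q-N\beta/2$ is
\[-\frac{\Gamma(1+N\gamma)}{N!\,\Gamma(1+\gamma)^N}\prod_{k=1}^{N-1}\frac{\pi}{\sin\pi k\gamma}\prod_{k=0}^{N-1}\big(\mu_1+e^{\i\pi\gamma(N-1-2k)}A+e^{-\i\pi\gamma(N-1-2k)}B\big).\]
In particular, it does not depend on $\eta_2$, $\eta_3$ or $\mu_3$.
\end{cor}

\begin{proof}
At $\xi=1$, only the terms $k=0$ and $k=N$ of $\mathsf R_N$ survive. At $a_1=-1-(N-1)\gamma$, we have $\xi_1^2=q^{1-N}$, and only the term $n=0$ of $\mathsf P_N$ survives. The Gamma functions simplify by telescoping and by the reflection formula.
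\end{proof}

\section{Free amplitudes}\label{sec-free}

\subsection{Fock spaces}

For $\eta\in\Cb$, let $\Fc_\eta$ be the Fock space spanned by vectors $\e_\eta(h)$, where $h=(h_n)_{n\ge1}\in\ell^2$, with $\la\e_\eta(h),\e_\eta(h')\ra=e^{\la h,h'\ra}$. The Taylor coefficients of $\e_\eta(h)$ span the vectors of \textit{finite level}, where $h_n$ has level $n$. These vectors carry the Feigin--Fuchs representation of the Virasoro algebra, with central charge $\cL$ and $L_0=\Delta_\eta+\text{level}$. It is an irreducible Verma module if $\eta\notin Q+\frac\beta2\Zb+\frac2\beta\Zb$ \cite{IK}. The formula
\[\big(\e_\eta(h),\e_{2Q-\eta}(h')\big)=\exp\Big(-\sum_n(-1)^nh_nh_n'\Big)\]
defines a bilinear pairing that identifies $\Fc_{2Q-\eta}$ isometrically with the dual of $\Fc_\eta$. For this pairing, $L_n$ has transpose $(-1)^nL_{-n}$. We use it to view Hilbert--Schmidt operators as tensors. The norm of an operator or of a multilinear form is always the Hilbert--Schmidt norm.

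For a charge distribution $\m$ in $\Db$ of total charge $\eta$, put
\[h_n(\m)=\frac1{\sqrt{2n}}\int u^n\,\d\m(u),\qquad|\m\ra=\E(\m)\,\e_\eta(h(\m)).\]
These vectors span a dense subspace of $\Fc_\eta$, even if $\m$ is a fixed distribution plus dipoles with charges $\pm2/R$ at real points near $0$. Indeed, sums of many short dipoles approximate every real $h\in\ell^2$, and an entire function that vanishes for real $h$ is zero. Note that $e^{-TL_0}|\m\ra=e^{-T\sum_i\Delta_{\eta_i}}|\m_T\ra$, where $\m_T$ is the image of $\m$ under $u\mapsto e^{-T}u$.

\textbf{Strips.} For a configuration $t$ in $\Db\setminus\{0\}$, we define $\V(t)|\m\ra=|\m+\beta\delta_t\ra$ for $\m$ supported near $0$. Explicitly, if $e^{-T}<|t_i|<1$ for all $i$, then
\begin{equation}\label{kernel}
\begin{split}
\big(\V(t)e^{-TL_0}\e_\eta(h),\e(h')\big)={}&e^{-T\Delta_\eta}\prod_{i<j}|t_i-t_j|^{2\gamma}\prod_i|t_i|^{\beta\eta/2}\\
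&\times\exp\Big(-\sum_n(-e^{-T})^nh_nh_n'-\sum_{i,n}\frac{\beta}{\sqrt{2n}}\big((e^{-T}/t_i)^nh_n+(-t_i)^nh_n'\big)\Big).
\end{split}
\end{equation}
As a density in $t$, this is symmetric under exchanging the two vectors and replacing $t$ by $-e^{-T}/t$.

\textbf{Pieces.} Fix a piece, and let $\m_0$ be the charge distribution of its marked points. Let $t$ be a configuration outside the sets $f_j(\overline\Db)$. We define a multilinear form $\Omega_t$ on the Fock spaces of the nodes by
\begin{equation}\label{defOmega}
\Omega_t\Big(\bigotimes_j|\m_j\ra\Big)=\E\Big(\m_0+\beta\delta_t+\sum_jf_{j*}\m_j\Big)\prod_j\prod_{\eta\delta_u\in\m_j}|f_j'(u)|^{\Delta_\eta}
\end{equation}
if the total charge is $2Q$, and by $0$ otherwise. If the piece has a bulk point, we include the magnetic factor. We normalize $\vartheta$ to vanish at the node and use the continuous branch on $f_j(\Db)$. The branch at the $t_i$ is irrelevant because $\sigma\in\Zb$.

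Write $\eta_j$ for the total charge of $\m_j$, and $h=(h(\m_j))_j$. Since all distributions are invariant under conjugation, the logarithms of the moduli in \eqref{defOmega} may be replaced by holomorphic logarithms. This gives
\begin{equation}\label{gauss}
\Omega_t\Big(\bigotimes_j\e_{\eta_j}(h^j)\Big)=\Phi(t)\exp\big(\tfrac12\B(\eta,h)+k^0_t\cdot\eta+k_t\cdot h\big),\qquad\B(\eta,h)=\frac12\sum_{j,j'}\iint b_{jj'}\,\d\m_j\,\d\m_{j'}.
\end{equation}
Here $\Phi(t)$ is $\E(\m_0+\beta\delta_t)$ times a phase. The kernels are $b_{jj}=\log\frac{f_j(u)-f_j(u')}{u-u'}$ and $b_{jj'}=\log(\pm(f_j(u)-f_{j'}(u')))$ for $j\ne j'$, chosen real at the origin. The linear term is the sum over $j$ of the integrals against $\m_j$ of $\frac\beta2\log(\pm\prod_i(t_i-f_j(u)))$ and of a function that is holomorphic near $\overline\Db$ and independent of $t$. The coefficients of the quadratic form $\B$ decay exponentially.

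Formula \eqref{gauss} also defines $\Omega_t$ on vectors of finite level when $t$ enters the punctured disks. For configurations $t^j$ in $\Db\setminus\{0\}$, \eqref{defOmega} and $\Delta_\beta=1$ give
\begin{equation}\label{compose}
\Omega_t\Big(\bigotimes_j\V(t^j)\psi_j\Big)=\Omega_{t\,\cup\,\bigcup_jf_j(t^j)}\Big(\bigotimes_j\psi_j\Big)\prod_{j,i}|f_j'(t_i^j)|.
\end{equation}

Up to a locally constant factor, $\Omega_t$ is the chiral correlation function of the free boson with background charge, where the charges at $z$ and $\bar z$ are $\alpha\pm2\sigma/\beta$. We recall its standard Ward identity (see \cite{FBZ,IK}). Let $\vf$ be a real rational vector field that has poles only at the nodes and vanishes at the marked points. Write $f_j^*\vf=\sum_n\vf_{j,n}u^{n+1}\pa_u$. Then $\vf$ acts on a tensor product of Virasoro modules by $\sum_{j,n}\vf_{j,n}L_n^{(j)}$ plus a scalar. The scalar comes from the weights of the marked points and the Schwarzian derivatives of the $f_j$. The Ward identities that define $\rho_v$ are $\rho_v(\vf\cdot\psi)=0$. The screening charges are primary fields of weight $1$, so for $\psi$ of finite level,
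\begin{equation}\label{freeward}
\Omega_t(\vf\cdot\psi)=-\sum_i\pa_{t_i}\big(\vf(t_i)\,\Omega_t(\psi)\big).
\end{equation}

\subsection{Gluing for the free field}

\begin{lem}\label{dictionary}
Let $t$ be a configuration on $\Sigma$ that avoids the marked points and the ends of the strips. Let $t_v$ and $t_e$ be its parts in the pieces and in the strips. As a density, the integrand of \eqref{expansion} is
\[C\prod_ee^{\cL T_e/24}\;\Big(\bigotimes_v\Omega_{t_v}\Big)\Big(\bigotimes_e\V(t_e)e^{-T_eL_0}\Big).\]
The contraction is over $\bigoplus_{\eta\in\frac2R\Zb}\Fc_\eta$ at each node, and $C\ne0$ does not depend on $t$ or the $T_e$.
\end{lem}

\begin{proof}
The state space $\Hc_+$ of \cite{XX1} consists of the $L^2$ functions of the boundary field $c+\sum_n\sqrt{2/n}\,x_n\cos n\theta$. Here $c\in\Rb/2\pi R\Zb$, and the $x_n$ are independent standard Gaussians. Up to normalization, we identify $\Hc_+$ with $\bigoplus_{\eta\in\frac2R\Zb}\Fc_\eta$ by
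\[\e_\eta(h)=e^{\i(\eta-Q)c/2}\exp\Big(\i\sum_nh_nx_n+\frac12\sum_nh_n^2\Big).\]
The pairing $(\cdot,\cdot)$ becomes the integral of the product of two functions, after the reflection $\theta\mapsto\pi-\theta$ in one of them. This reflection is the change of parametrization from an incoming arc to an outgoing one.

Equip the half-disk $\{u=e^{-s+\i\theta}\}$ with a metric $e^{\varsigma(s)}(ds^2+d\theta^2)$, where $\varsigma=0$ for $s\le1$ and $\varsigma'=-2$ for large $s$. Its free amplitude with insertions $\m$ is $|\m\ra$, times a constant and the Weyl factors of the insertions. Indeed, by Gauss--Bonnet and radial symmetry, the curvature term depends on the boundary field only through $e^{-\i Qc/2}$. The harmonic extension of the boundary field contributes $e^{\i\eta c/2}e^{\i\sum h_n(\m)x_n}$. The Gaussian free field with mixed boundary condition contributes $\E(\m)\prod_{i,j}|1-u_iu_j|^{-\eta_i\eta_j/4}=\E(\m)e^{\frac12\sum h_n(\m)^2}$.

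Glue such half-disks to all the arcs of a piece. By the gluing theorem, the result is a free correlation function of the disk, which is a constant times \eqref{defOmega} by Section \ref{sec-cg}. The vectors $|\m\ra$ span a dense subspace, so the amplitude of the piece is a constant times $\Omega_{t_v}$.

Now glue a half-disk to a strip of length $T$. We obtain a half-disk with insertions $\m_T+\beta\delta_{t_e}$, whose metric is multiplied by $e^\rho$ with $\rho(s)=\varsigma(s-T)-\varsigma(s)$. Integration by parts gives
\[\int(|d\rho|_g^2+2K_g\rho)\,\d v_g=\pi\int_0^\infty(\rho'^2-2\varsigma''\rho)\,\d s=4\pi T.\]
The Weyl anomaly is the exponential of $\frac{\cL}{96\pi}$ times this integral. So the amplitude of the strip is a constant times $e^{\cL T/24}\V(t_e)e^{-TL_0}$. We conclude by gluing all the pieces and strips.
\end{proof}

\subsection{Norm estimates}

The formulas \eqref{kernel}--\eqref{compose} make sense for complex $\beta$ and complex charges, with $Q=\frac\beta2-\frac2\beta$ and with $\sigma$ fixed. The size of $t$ is at most a fixed $N$. In the estimates below:
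\begin{itemize}
\item $\beta$ lies in a small complex neighborhood of a point of $(0,\sqrt2)$;
\item the charges of the marked points lie in a compact set on which $\Re a>-1$ and $\Re(\alpha\beta)>-2$;
\item the charges $\eta=(\eta_j)$ of the nodes have bounded imaginary parts.
\end{itemize}

\begin{lem}\label{normpiece}
The integral $\Ac_v^{(n)}=\int\Omega_t\,\d\nu_n(t)$, over configurations outside the sets $f_j(\overline\Db)$, converges in norm on $\bigotimes_j\Fc_{\eta_j}$. It is holomorphic in $\beta$ and the charges on the set where the total charge is $2Q$. Its norm is at most $Ce^{-\delta|\eta|^2}$ for some $\delta>0$.
\end{lem}

\begin{proof}
\textbf{Step 1: The quadratic form.} We use an inequality of Grunsky type due to Nehari \cite{Neh}, whose proof we recall. Choose $r>1$ such that the $f_j$ are injective with disjoint images on a neighborhood of $r\overline\Db$, and such that these images avoid the marked points. Let $\m_j$ be real signed measures of finite energy with compact support in $\Db$. They need not be invariant under conjugation, but we assume $\sum_j\eta_j=0$.

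Put $\m=\sum_jf_{j*}\m_j$. Its logarithmic energy is the supremum over functions $\varphi$ of $2\int\varphi\,\d\m-\frac1{2\pi}\int|\nabla\varphi|^2$. Restricting to functions supported in the sets $f_j(r\Db)$ gives
\[-\iint\log|p-p'|\,\d\m\,\d\m\ge\sum_j\iint\log\Big|\frac{r^2-u\bar u'}{r(u-u')}\Big|\,\d\m_j\,\d\m_j.\]
Every finitely supported complex sequence $h$ arises from such measures. Hence
\begin{equation}\label{nehari}
\Re\B(\eta,h)\le r^{-2}\|h\|^2-\tfrac12|\eta|^2\log r\qquad\text{for all }h\text{ and all real }\eta\text{ with }\textstyle\sum_j\eta_j=0.
\end{equation}

\textbf{Step 2: The Gaussian integral.} The squared norm of $\Omega_t$ is the integral of the squared modulus of \eqref{gauss} against the standard complex Gaussian measure in $h$. By \eqref{nehari}, the $h$-part of $\B$ is a trace class matrix of operator norm less than $1$. So this integral equals
\[C|\Phi(t)|^2e^{2\Re k^0_t\cdot\eta}\exp\sup_h\big(\Re\B(\eta,h)+2\Re k_t\cdot h-\|h\|^2\big),\]
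where $C$ is a determinant that depends only on the $f_j$. Substitute $h=\bar k_t+h'$, so that the last two terms become $\|k_t\|^2-\|h'\|^2$. The entries of $k_t$ are uniformly bounded. By neutrality, $\eta$ is at bounded distance from a real vector with zero sum. Since the coefficients of $\B$ are summable, \eqref{nehari} bounds the supremum by $\|k_t\|^2-\frac14|\eta|^2\log r+C$.

\textbf{Step 3: Integrability.} Say that $t_i$ is \textit{near} the node $j$ if $t_i=f_j(z_i)$ with $1<|z_i|<r$. Up to an exponentially decaying error, the $n$-th entry of $k_t$ at $j$ is $-\beta(2n)^{-1/2}\sum z_i^{-n}$, where the sum is over the points near $j$. Therefore
\[e^{\|k_t\|^2/2}\le C\prod_j\ \prod_{i,i'\text{ near }j}|z_i\bar z_{i'}-1|^{-|\gamma|}.\]
We have $|z\bar z'-1|\ge\max(|z-z'|,|z|-1)$ for $|z|,|z'|>1$. So the factors $|t_i-t_{i'}|^{2\Re\gamma}$ of $|\Phi|$ compensate the terms with $i\ne i'$, and what remains is at most $C\prod(|z_i|-1)^{-\gamma'}$. Here $\gamma'=|\gamma|+2N(|\gamma|-\Re\gamma)$, which is less than $\frac12$ for $\beta$ close enough to $(0,\sqrt2)$. For the other pairs, we use $|t_i-t_{i'}|\le(1+|t_i|)(1+|t_{i'}|)$. Finally,
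\[k_t^0\cdot\eta=\frac\beta2\sum_j\eta_j\sum_i\log(1+|t_i|)+O(|\eta|).\]
We obtain $\|\Omega_t\|\le Ce^{-\delta|\eta|^2}\prod_i\mathsf w(t_i)$, where $\mathsf w$ is bounded except as follows:
\begin{itemize}
\item it is $O(\mathrm{dist}^{-\gamma'})$ at the curves $f_j(\pa\Db)$;
\item it is $O(\mathrm{dist}^{\Re a})$ at a boundary marked point and $O(\mathrm{dist}^{\Re(\alpha\beta)/2})$ at $z$ and $\bar z$.
\end{itemize}
By neutrality, $\mathsf w(t)=O(|t|^{-2})$ at infinity. Thus $\mathsf w(y)$ is integrable on the boundary, and $\mathsf w(w)\mathsf w(\bar w)$ is integrable in the bulk. The matrix elements of $\Omega_t$ are holomorphic in the parameters, so the lemma follows.
\end{proof}

\section{Spectral resolution of the strip}\label{sec-spec}

Fix a node $j$. We give the positive and negative real axes the values of $\mu_\pa$ on the corresponding sides of the node. For $T>0$, define
\[U^{(n)}(T)=\int_{e^{-T}<|t_i|<1}\V(t)e^{-TL_0}\,\d\nu_n(t):\Fc_\eta\to\Fc_{\eta+n\beta}.\]
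We let $U=\sum_nU^{(n)}$ act on $\Kc_\eta=\bigoplus_{k=0}^N\Fc_{\eta+k\beta}$, discarding the components beyond $k=N$. This operator is triangular, with diagonal $e^{-TL_0}$. By the symmetry of \eqref{kernel}, the transpose of $U^{(n)}$ is the operator $U^{(n)}$ of the opposite node $j'$.

\begin{lem}\label{holo}
The family $U(T)$ extends to a semigroup of Hilbert--Schmidt operators on $\{\Re T>0\}$, holomorphic in $(T,\beta,\eta)$. Locally uniformly in $T$, we have $\|U(T)\|\le Ce^{-\delta|\eta|^2}$.
\end{lem}

\begin{proof}
Write $t_i=e^{-Ts_i+\i\theta_i}$ with $0<s_1\le\cdots\le s_n<1$. Then $\d y=Te^{-Ts}\,\d s$ and $\d^2w=Te^{-2Ts}\,\d s\,\d\theta$. In \eqref{kernel}, we have $|t_i|=e^{-Ts_i}$, and $|t_i-t_{i'}|=e^{-Ts_i}|1-t_{i'}/t_i|$ for $i<i'$. If $s_i=s_{i'}$, the last factor does not depend on $T$. The set of pairs with $s_i<s_{i'}$ is invariant under conjugation, so for these pairs we may replace $|1-t_{i'}/t_i|^{2\gamma}$ by the principal value $(1-t_{i'}/t_i)^{2\gamma}$. The integrand is now holomorphic in $T$ for $\Re T>0$, on a domain of integration that does not depend on $T$.

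We estimate its norm as in Steps 2 and 3 of Lemma \ref{normpiece}. The quadratic form in \eqref{kernel} has operator norm $e^{-\Re T}<1$. The prefactor is at most $Ce^{-\delta|\eta|^2}\prod_{i<i'}|t_i-t_{i'}|^{2\Re\gamma}$. The linear terms contribute
\[\prod_{i,i'}|1-t_i\bar t_{i'}|^{-|\gamma|}\,\big|1-e^{-2\Re T}/(t_i\bar t_{i'})\big|^{-|\gamma|}.\]
For each pair, at most one of these two moduli is small, and each is at least a constant times $|t_i-t_{i'}|$. So the norm of the integrand is at most $Ce^{-\delta|\eta|^2}\prod_i(s_i(1-s_i))^{-\gamma'}$. This is integrable because $2\gamma'<1$.

For real $T$ and $T'$, the semigroup law follows by splitting a configuration at the circle $|u|=e^{-T}$. Indeed, $\V(t)\V(t')=\V(t\cup t')$ when $t'$ lies closer to $0$ than $t$, and $e^{-TL_0}\V(t')=e^{-nT}\V(e^{-T}t')e^{-TL_0}$ when $t'$ has size $n$. The law extends to complex $T,T'$ by holomorphy.
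\end{proof}

We call $\eta$ \textit{nonresonant} if none of the numbers
\begin{equation}\label{gaps}
\Delta_{\eta+k\beta}-\Delta_{\eta+k'\beta}=(k-k')\big(a+1+(k+k'-1)\gamma\big),\qquad0\le k'<k\le N,
\end{equation}
is an integer. Let $\pi_{k,l}$ be the orthogonal projection of $\Kc_\eta$ onto level $l$ of $\Fc_{\eta+k\beta}$.

\begin{prop}[\textbf{Spectral resolution}]\label{spectral}
If $\eta$ is nonresonant, there are triangular projections $\Pi_{k,l}$ on $\Kc_\eta$, holomorphic in $(\beta,\eta)$, such that
\[U(T)=\sum_{k=0}^N\sum_{l\ge0}e^{-T(\Delta_{\eta+k\beta}+l)}\,\Pi_{k,l}.\]
The diagonal of $\Pi_{k,l}$ is $\pi_{k,l}$, and $\Pi_{k,l}=\Pi_{k,l}\pi_{k,l}\Pi_{k,l}$. For fixed $T>0$, the term $(k,l)$ has norm at most $Ce^{-\delta|\eta|^2-lT/2}$. This bound is uniform as long as the numbers \eqref{gaps} stay at a fixed distance from $\Zb$.
\end{prop}

\begin{proof}
Put $\varpi_k=\exp(-2\pi\i\Delta_{\eta+k\beta})$, and let $\Upsilon$ be the shift $T\mapsto T+2\pi\i$ acting on functions of $T$. The operator $D_k(T)=U(T+2\pi\i)-\varpi_kU(T)$ is triangular, and its $k$-th diagonal block vanishes. It therefore maps $\bigoplus_{k'\ge k}\Fc_{\eta+k'\beta}$ into $\bigoplus_{k'>k}\Fc_{\eta+k'\beta}$, so $D_N\cdots D_0=0$. Evaluating at $T/(N+1)$ and using the semigroup law, we get
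\[\prod_{k=0}^N(\Upsilon-\varpi_k)\,U=0.\]
The $\varpi_k$ are distinct. By Lagrange interpolation, $U=\sum_kU_k$, where
\[U_k=\prod_{k'\ne k}\frac{\Upsilon-\varpi_{k'}}{\varpi_k-\varpi_{k'}}\,U,\qquad\Upsilon U_k=\varpi_kU_k.\]
Thus $e^{T\Delta_{\eta+k\beta}}U_k(T)$ is holomorphic and $2\pi\i$-periodic on $\Re T>0$. It is the sum of a Laurent series $\sum_{l\in\Zb}e^{-Tl}\Pi_{k,l}$, whose coefficients are holomorphic in $(\beta,\eta)$. The stated bound follows from Cauchy's estimate on the line of real part $T/2$ and Lemma \ref{holo}. Here we use that $\Re\Delta_{\eta+k\beta}$ is bounded below and that $\Im\Delta_{\eta+k\beta}=O(1+|\eta|)$.

Comparing coefficients in $U(T)U(T')=U(T+T')$ shows that $\Pi=\Pi_{k,l}$ is a projection. It is triangular, and its diagonal is the corresponding coefficient $\pi=\pi_{k,l}$ of $e^{-TL_0}$, where $\pi_{k,l}=0$ for $l<0$. In particular $\pi\Pi\pi=\pi$, which implies that $\Pi-\Pi\pi\Pi$ is a projection. It is also strictly triangular, hence nilpotent, hence zero. For $l<0$, this gives $\Pi_{k,l}=0$.
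\end{proof}

For $\psi\in\Fc_\eta$ of level $l$, we define the eigenvector $\mathsf W\psi=\Pi_{0,l}\psi$, and we denote its component in $\Fc_{\eta+n\beta}$ by $\mathsf W^{(n)}\psi$. Equivalently, $\mathsf W^{(n)}\psi$ is the coefficient of $e^{-T(\Delta_\eta+l)}$ in $U^{(n)}(T)\psi$.

\begin{cor}\label{striptensor}
Let $e=\{j,j'\}$ be an edge, let $\beta R\in2\Zb$, and let $\Lambda$ be a coset of $\frac2R\Zb$ in $\Cb$. Suppose that for $\eta\in\Lambda\cup(2Q-\Lambda)$, the numbers \eqref{gaps} stay at a fixed distance from $\Zb$. Then for $n\le N$, the tensor of the operator $U^{(n)}(T)$ on $\bigoplus_{\eta\in\Lambda}\Fc_\eta$ is
\[\sum_{\eta\in\Lambda}\sum_{l\ge0}e^{-T(\Delta_\eta+l)}\sum_{i+i'=n}\big(\mathsf W_j^{(i)}\otimes\mathsf W_{j'}^{(i')}\big)\mathsf K_{\eta,l}.\]
Here $\mathsf K_{\eta,l}\in\Fc_\eta\otimes\Fc_{2Q-\eta}$ is the inverse of the pairing at level $l$. The series converges absolutely in norm.
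\end{cor}

\begin{proof}
Let $\Pi=\Pi\pi\Pi$ be the projection attached to level $l$ of $\Fc_\eta$, and write $\mathsf K_{\eta,l}=\sum_b\psi_b\otimes\psi^b$. We have $\Delta_{2Q-\eta}=\Delta_\eta$. Comparing coefficients in $(U_j(T)x,\psi^b)=(x,U_{j'}(T)\psi^b)$ gives $(\Pi x,\psi^b)=(x,\mathsf W_{j'}\psi^b)$. Hence $\Pi x=\Pi\pi\Pi x=\sum_b(x,\mathsf W_{j'}\psi^b)\,\mathsf W_j\psi_b$. The convergence follows from the bound in Proposition \ref{spectral}.
\end{proof}

\section{Conformal bootstrap}\label{sec-boot}

\subsection{Pieces evaluated on eigenvectors}

Fix a piece $v$ whose nodes carry nonresonant charges $\eta_j$, with $N_v\in\{0,\ldots,N\}$. Put $\Ac_v=\sum_{n\le N}\Ac_v^{(n)}$. On vectors of finite level in $\bigotimes_j\Fc_{\eta_j}$, define
\[\omega_v=\Ac_v\circ\bigotimes_j\mathsf W_j.\]
By neutrality, only the terms with $N_v$ screening charges in total contribute.

\begin{prop}\label{vertex}
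Let $\beta\in(0,\sqrt2)$, and suppose also that $\eta_j\notin Q+\frac\beta2\Zb+\frac2\beta\Zb$ for every node. Then $\omega_v=C_v\,\rho_v$.
\end{prop}

\begin{proof}
\textbf{Step 1: $\omega_v$ as a regularized integral.} Let $\chi$ be a smooth radial function with values in $[0,1]$ that vanishes near $0$ and equals $1$ for $|u|\ge\frac12$. For auxiliary variables $T_j>0$, let $\chi_T$ equal $\chi(e^{T_j}u)$ at $f_j(u)$, and $1$ outside the disks. Let $\psi=\bigotimes_j\psi_j$, where $\psi_j$ has level $l_j$. Put
\[\Psi_j=\sum_{n\le N}\int_{|t_i|<1}\prod_i\chi(t_i)\,\V(t)\psi_j\,\d\nu_n(t)\in\Kc_{\eta_j}.\]
This converges by the estimate in Lemma \ref{holo}, and its component in $\Fc_{\eta_j}$ is $\psi_j$. Split each configuration at the curves $f_j(\pa\Db)$ and $f_j(e^{-T_j}\pa\Db)$. By \eqref{compose},
\begin{equation}\label{cutoff}
\int\prod_i\chi_T(t_i)\,\Omega_t(\psi)\,\d\nu_{N_v}(t)=\Ac_v\Big(\bigotimes_je^{T_j(\Delta_{\eta_j}+l_j)}U(T_j)\Psi_j\Big).
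\end{equation}
By Proposition \ref{spectral}, the right-hand side is an absolutely convergent series of exponentials $e^{-\sum_jx_jT_j}$, where
\[x_j=\Delta_{\eta_j+k\beta}-\Delta_{\eta_j}+l-l_j,\qquad0\le k\le N,\quad l\ge0.\]
Only finitely many exponents have real part below any given bound, so the coefficients of such a series are determined by its sum. By nonresonance, $x_j=0$ only for $k=0$ and $l=l_j$. By triangularity, $\pi_{0,l}\Pi_{0,l}=\pi_{0,l}$, so $\Pi_{0,l_j}\Psi_j=\Pi_{0,l_j}\pi_{0,l_j}\Psi_j=\mathsf W\psi_j$. Hence $\omega_v(\psi)$ is the constant term of \eqref{cutoff}.

\textbf{Step 2: Ward identities.} Let $\vf$ be as in \eqref{freeward}. The right-hand side of \eqref{freeward} is a divergence for the flow of $\vf$ on configurations. For small times, this flow is defined on the support of $\chi_T$, and it preserves the half-plane, the marked points and $\mu_\pa$. At time $s$, it changes all chordal distances by factors $1+O(s)$. We may therefore change variables by the flow and differentiate under the integral at $s=0$. This gives
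\begin{equation}\label{ibp}
\int\prod_i\chi_T(t_i)\,\Omega_t(\vf\cdot\psi)\,\d\nu_{N_v}=\int\vf\Big(\prod_i\chi_T(t_i)\Big)\,\Omega_t(\psi)\,\d\nu_{N_v}.
\end{equation}

Define $\Psi_{j,n}$ like $\Psi_j$, with $\prod_i\chi(t_i)$ replaced by its derivative along $u^{n+1}\pa_u$. This vector has no component in $\Fc_{\eta_j}$, and its norm is $O(2^{-n})$ as $n\to\infty$. The coefficients $\vf_{j,n}$ are bounded, and they vanish for $n$ sufficiently negative. The right-hand side of \eqref{ibp} is the sum, over $j$ and $n$, of $\vf_{j,n}e^{-nT_j}$ times the right-hand side of \eqref{cutoff} with $\Psi_j$ replaced by $\Psi_{j,n}$.

Since $\Pi_{0,l}\Psi_{j,n}=0$ for all $l$, every exponent of $T_j$ in the term $(j,n)$ lies in $\Delta_{\eta_j+k\beta}-\Delta_{\eta_j}+\Zb$ for some $k\ge1$. None of them is zero. Taking constant terms in \eqref{ibp}, we get $\omega_v(\vf\cdot\psi)=0$. The Fock modules are Verma modules, so $\omega_v$ is a multiple of $\rho_v$.

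\textbf{Step 3: The multiple.} Let $\psi$ be the product of the highest weight vectors. We fix $N_v$ and $\sigma$, and let $\gamma$ vary in a thin connected complex neighborhood of $(0,\frac12)$. The exponents of the marked points vary in the half-planes $\Re a>-1$ and $\Re(\alpha\beta)>-2$. Those of the nodes are constrained only by neutrality. This parameter set is connected. It remains so after removing the resonances, which form a locally finite family of complex hyperplanes. On the remaining set, $\omega_v(\psi)$ is holomorphic by Lemma \ref{normpiece} and Proposition \ref{spectral}, and Step 1 applies.

For small $\gamma$, this set meets the domain \eqref{domains} in a nonempty open set. If $\gamma$ is also real, then \eqref{gaps} shows that all nonzero exponents $x_j$ have positive real part there. The constant term of \eqref{cutoff} is then its limit as $T_j\to\infty$, which is the convergent integral $\int\Omega_t(\psi)\,\d\nu_{N_v}$. By M\"obius covariance, this integral is \eqref{normalization} times \eqref{defH} or \eqref{defG}. By \eqref{goal} and analytic continuation, $\omega_v(\psi)=C_v\,\rho_v(\psi)$ on the whole parameter set.
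\end{proof}

\subsection{Proof of Theorem \ref{thm-boot}}

The Euler characteristic of $\Sigma$ is the number of pieces minus the number of edges, so every labeling satisfies $\sum_vN_v=N$. If $N\notin\Nb$, both sides of the theorem vanish. Suppose $N\in\Nb$.

For small $\zeta\in\Cb$, shift the electric charges of the marked points by $\zeta\epsbf$. At the node $j$, take the direct sum of the $\Fc_\eta$ over $\eta\in\zeta\epsilon_j+\frac2R\Zb$. Define
\[Z(\zeta)=\prod_ee^{\cL T_e/24}\sum_{\sum n_v+\sum n_e=N}\Big(\bigotimes_v\Ac_v^{(n_v)}\Big)\Big(\bigotimes_eU^{(n_e)}(T_e)\Big).\]
By Lemmas \ref{normpiece} and \ref{holo}, the sum over the charges converges uniformly, and $Z$ is holomorphic near $0$. By \eqref{expansion}, Lemma \ref{dictionary} and Fubini's theorem, we have $\la V\ra_{\Sigma,g}=CZ(0)$.

The numbers $\gamma$ and $\beta/R$ are rational. So there is an integer $D$ such that $\frac1D\Zb$ contains $\beta(Q+\frac\beta2\Zb+\frac2\beta\Zb)$, as well as $\beta\eta$ and the numbers \eqref{gaps} for all $\eta\in\frac2R\Zb$. Recall that $\epsilon_j\neq0$ at every node. If $r>0$ is small enough, the hypotheses of Corollary \ref{striptensor} and Proposition \ref{vertex} therefore hold for all node charges, uniformly on the circle $|\zeta|=r$.

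On this circle, insert Corollary \ref{striptensor} on every edge, and group each $\mathsf W_j$ with the piece containing $j$. The piece $v$ contributes $\omega_v$ if $N_v\in\Nb$, and $0$ otherwise. By Proposition \ref{vertex},
\[Z(\zeta)=\sum_{\etabf}\sum_{\lbf}\Bc_\lbf(\etabf+\zeta\epsbf)\prod_vC_v(\etabf+\zeta\epsbf)\qquad\text{for }|\zeta|=r.\]
By Proposition \ref{spectral}, the term $(\etabf,\lbf)$ is at most $C\exp(-\delta|\etabf|^2-\frac12\sum_el_eT_e)$, uniformly on the circle. Each term is meromorphic in $\zeta$. It has no pole for $0<|\zeta|\le r$, because the charges are nonresonant and the Verma modules are irreducible there. So its average over the circle is its finite part at $0$, and this finite part satisfies the same bound. The average of $Z$ over the circle is $Z(0)$. This proves the theorem.\qed

\end{document}
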